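\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newproof{proof}{Proof}
\newdefinition{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\begin{frontmatter}
\title{Locally generic failure of finite-dimensional Lipschitz reduction for reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an open set of smooth nonlinearities $f$ in which a generic reaction-diffusion system $u_t=\Delta u+f(u)$ in the three-dimensional cube has the following property: its global attractor, although of finite fractal dimension, contains almost similar copies of all finite subsets of a Hilbert space. Such an attractor has infinite Assouad dimension and admits no bi-Lipschitz embedding, linear or not, into a Euclidean space. In particular, the system has no inertial manifold and no quadratic Lyapunov functional of the kind given by the Frequency Theorem. Hence, for systems in cubes, genericity cannot replace the Spectral Gap Condition. The proof uses the group $\pi_3(O)$ to produce homoclinic tangencies between slow and fast modes arbitrarily deep in the spectrum.
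\end{abstract}
\end{frontmatter}

\section{Introduction}
Let us first state the result. Put $\Omega=(0,\pi)^3$ and $\HH=L_2(\Omega;\R^m)$, with the norm $|\cdot|$. We study the autonomous and spatially homogeneous system
\begin{equation}\label{RD}
u_t=\Delta u+f(u)\ \text{ in }\Omega,\qquad \partial_n u=0\ \text{ on }\partial\Omega.
\end{equation}
Let $\mathfrak F$ be the set of smooth maps $f\colon\R^m\to\R^m$ such that $f(u)+u$ is bounded together with each of its derivatives. With the topology of uniform convergence of all derivatives it is a Baire space. For $f\in\mathfrak F$ system \eqref{RD} has a global attractor $\mathcal A_f\subset\HH$. It is the union of all bounded complete trajectories, and its fractal dimension is finite \cite{Temam}. Consider the following property of a set $\mathcal A\subset\HH$.

\begin{description}
\item[\textbf{(UNI)}] For any points $e_0,\dots,e_K$ of a Euclidean space of any dimension and any $\varepsilon>0$ there are $v_0,\dots,v_K\in\mathcal A$ and $r>0$ such that
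\begin{equation}\label{uni}
\bigl|\,r^{-1}|v_i-v_j|-|e_i-e_j|\,\bigr|<\varepsilon\quad\text{for all }i,j.
\end{equation}
\end{description}

\begin{theorem}\label{main}
Let $m\ge608$. There are a nonempty open set $\mathfrak U\subset\mathfrak F$ and a residual subset $\mathfrak R\subset\mathfrak U$ such that $\mathcal A_f$ satisfies \textbf{(UNI)} for every $f\in\mathfrak R$.
\end{theorem}

\begin{corollary}\label{cor}
For $f\in\mathfrak R$ the attractor has infinite Assouad dimension, has no bi-Lipschitz embedding into any $\R^n$, and lies in no finite-dimensional Lipschitz submanifold of $\HH$. In particular, \eqref{RD} has no inertial manifold. The same holds, with the same $f$, in the cube $(0,\pi)^d$ and on the torus $(\R/2\pi\mathbb Z)^d$ for every $d\ge3$.
\end{corollary}

The manifolds excluded here need not be graphs, and they need not be invariant or attracting. The bound $d\ge3$ is sharp, since for $d\le2$ every $f\in\mathfrak F$ has an inertial manifold. We made no attempt to minimize $m$.

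Inertial manifolds were introduced by C.~Foias, G.~R.~Sell and R.~Temam \cite{FST} in order to reduce the limit dynamics of a dissipative PDE to a Lipschitz ODE. The standard sufficient condition is the Spectral Gap Condition, whose sharp form is due to M.~Miklav\v{c}i\v{c} \cite{Mik} and A.~V.~Romanov \cite{Rom94}. M.~M.~Anikushin \cite{Ani} identified it as a frequency inequality and showed that this inequality is equivalent to the existence of one quadratic Lyapunov functional for a whole class of nonlinearities. Optimality of this kind concerns the worst member of a class. It leaves open the possibility that a typical equation with a local nonlinearity can be reduced without any gap.

The three-dimensional cube is the natural place to test this possibility. Its spectral gaps are bounded, and nevertheless scalar equations have inertial manifolds, by the Spatial Averaging Principle of J.~Mallet-Paret and G.~R.~Sell \cite{MPS}. This principle was connected with the Frequency Theorem in \cite{Ani25}, and A.~Kostianko, C.~Sun and S.~Zelik \cite{KSZ} extended it to Ginzburg--Landau equations with cross-diffusion. Theorem \ref{main} shows that no method can cover generic systems.

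Earlier negative results are of three types. First, there may be no \emph{normally hyperbolic} inertial manifold. This was shown by J.~Mallet-Paret, G.~R.~Sell and Z.~Shao \cite{MPSS} in dimension four, and by Romanov \cite{Rom00,Rom16} for systems \eqref{RD}; one of the systems in \cite{Rom16} still has an inertial manifold. Second, a parity argument from \cite{Rom00} excludes $C^1$ inertial manifolds for some nonlocal equations. The third type is the closest to our work. A.~Eden, V.~Kalantarov and S.~Zelik \cite{EKZ} built abstract nonlinearities whose attractors lie in no Lipschitz, or even log-Lipschitz, manifold. The use of the doubling property as an obstruction goes back to their paper. A.~Kostianko and S.~Zelik \cite{KZ} gave a one-dimensional system with advection that has no Lipschitz inertial manifold. These two constructions prescribe the interaction of infinitely many modes exactly, in order to get superexponentially converging trajectories, and they say nothing about nearby equations.

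Our argument involves only finitely many modes at a time and ends with a Baire argument, as in the work of S.~Newhouse \cite{New}. We use several other known ideas. Robust tangencies of large codimension were constructed by P.~Barrientos and A.~Raibekas \cite{BR}. Composition of derivatives along homoclinic transitions is the method of C.~Bonatti, L.~D\'iaz and E.~Pujals \cite{BDP}. Pairs of points on one strong stable leaf are the obstruction to a center manifold in the theorem of C.~Bonatti and S.~Crovisier \cite{BC}. Localized perturbations were combined with unique continuation in \cite{BP,BJR}. The use of $\pi_3$ follows R.~M.~W.~Wood's proof that quaternionic matrices have left eigenvalues \cite{Wood}. Here it overcomes the unbounded multiplicities of the Laplace eigenvalues.

Section \ref{S2} collects facts on connecting orbits. In Section \ref{S3} we construct a model system. In Section \ref{S4} we study localized perturbations and define $\mathfrak U$. Section \ref{S5} produces tangencies at any prescribed place of the spectrum. In Section \ref{S6} we use them to make many trajectories approach each other at a high exponential rate. The slower components of their differences can then be prescribed freely, which proves Theorem \ref{main}. Section \ref{S7} contains the consequences for inertial manifolds.

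\section{Connecting orbits and long passages}\label{S2}
Functions on $\Omega$ are extended to $\R^3$ by reflections in the faces. Nonlinear statements are understood in $C(\overline\Omega;\R^m)$, where the semiflow is smooth for $t>0$. By parabolic smoothing, bounded complete trajectories that are close in $\HH$ are close in every $C^k$.

Let $G(t,s)\in\mathcal L(\HH)$ be the evolution operator of
\begin{equation}\label{lin}
w_t=\Delta w+V(t,x)w,
\end{equation}
where $V$ is a smooth bounded matrix. The \emph{variational equation} of a trajectory $u$ has $V=f'(u)$. The \emph{difference equation} of two trajectories $u,v$ has $V=\int_0^1f'(u+s(v-u))\,ds$ and is solved by $v-u$. We use backward uniqueness \cite{Temam} and unique continuation \cite{SS} in the following form (the Carleman estimates apply componentwise).
\begin{description}
\item[\textbf{(UC)}] The operator $G(t,s)$ is injective and has dense range. If a solution of \eqref{lin}, or of the adjoint equation, in $I\times\R^3$ vanishes on $I\times O$ with $O$ open and nonempty, then it vanishes on $I\times\R^3$.
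\end{description}

Let $p$ be a $T$-periodic trajectory. Denote by $M$ its monodromy operator and by $\rho_1,\rho_2,\dots$ its multipliers, repeated according to multiplicity and ordered by decreasing modulus (a finite list is completed by zeros). The numbers $T^{-1}\log|\rho_j|$ are its \emph{rates}. We call $n$ a \emph{gap index} if $|\rho_n|>|\rho_{n+1}|$, and in this case we fix $\theta$ with $|\rho_n|>e^{\theta T}>|\rho_{n+1}|$.

If $V-f'(p)\to0$ as $t\to+\infty$, the solutions of \eqref{lin} that are $O(e^{\theta t})$ as $t\to+\infty$ form closed subspaces $\F_n(t)$ of codimension $n$. If $V-f'(p)\to0$ as $t\to-\infty$, the solutions that are $O(e^{\theta t})$ as $t\to-\infty$ form subspaces $\E_n(t)$ of dimension $n$. These spaces do not depend on $\theta$. They depend smoothly on $V$ in the supremum norm over the corresponding half-line \cite[Section 7.6]{Henry}.

All periodic orbits below are hyperbolic and have the same number $n_0$ of multipliers with $|\rho_j|\ge1$. A \emph{connection} is a nonperiodic trajectory asymptotic to such orbits as $t\to\pm\infty$. The convergence is exponential and has an asymptotic phase. A connection is \emph{$n$-transversal} if $\E_n\oplus\F_n=\HH$ for its variational equation. For $n=n_0$ this is the usual transversality of the stable and unstable manifolds, and we just say \emph{transversal}. Transversal connections persist under small changes of $f$ and depend smoothly on parameters.

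The next lemma is the shadowing lemma for noninvertible maps \cite{HL,Henry94}, applied to Poincar\'e maps. Indeed, transversality gives an exponential dichotomy along each link of the chain, and at the junctions both the points and the dichotomy projectors agree up to exponentially small errors.

\begin{lemma}\label{glue}
Let $u$ and $c$ be transversal connections with $u-p\to0$ as $t\to+\infty$ and $c-p\to0$ as $t\to-\infty$. For every large integer $L$ there is a transversal connection $u*c$ which is $O(e^{-\alpha L})$-close to $u(t)$ for $t\le LT/2$, is $O(e^{-\alpha L})$-close to $c(t-LT)$ for $t\ge LT/2$, and is asymptotic to $c(t-LT)$ as $t\to+\infty$. Here $\alpha>0$. For compact families of such data with fixed periodic orbits, the estimates are uniform and $u*c$ depends continuously on the parameter.

Longer chains can be glued in the same way. If $h$ is a transversal homoclinic orbit of $\gamma$, then $\cdots*h*h*\cdots$ is a hyperbolic periodic orbit with the same $n_0$, and the two one-sided infinite chains are transversal connections between this orbit and $\gamma$.
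\end{lemma}

Now let $\HH=\HH_1\oplus\dots\oplus\HH_s$ be the spectral decomposition of $M$ determined by several gap indices. The moduli decrease from left to right, and only $\HH_s$ is infinite-dimensional.

\begin{lemma}\label{pass}
Let $V^-$ on $[0,\infty)$ and $V^+$ on $(-\infty,0]$ be sufficiently close to $f'(p)$ and converge to it exponentially. Let $V_L$ be $O(e^{-\alpha L})$-close to $V^-(t)$ on $[0,LT/2]$ and to $V^+(t-LT)$ on $[LT/2,LT]$. Then the evolution operator of $V_L$ is
\begin{equation}\label{fact}
G_L(LT,0)=C_L^+\diag(D_1,\dots,D_s)\,C_L^-,
\end{equation}
where $D_j=D_j(L)\in\mathcal L(\HH_j)$ and the following holds as $L\to\infty$.

1) The operators $C_L^\pm$ converge in norm to isomorphisms $C^\pm$ determined by $V^\pm$. The operator $C^-$ maps the spaces $\F_n(0)$ of $V^-$ onto the sums $\HH_{j+1}\oplus\dots\oplus\HH_s$. The operator $C^+$ maps the sums $\HH_1\oplus\dots\oplus\HH_j$ onto the spaces $\E_n(0)$ of $V^+$.

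2) If $\rho$ lies in the gap between $\HH_j$ and $\HH_{j+1}$, then $\rho^L\|D_i^{-1}\|\to0$ for $i\le j$ and $\rho^{-L}\|D_i\|\to0$ for $i>j$.

3) If $M=\rho R$ on $\HH_j$, where $\rho>0$ and $R$ preserves a Euclidean norm, then we may take $D_j=\rho^LR^L$.

\noindent All this is continuous and uniform in compact families.
\end{lemma}
\begin{proof}
Put $M_k=G_L((k+1)T,kT)$ for $0\le k<L$ and $M_k=M$ for other $k\in\mathbb Z$. By roughness of dichotomies \cite[Section 7.6]{Henry}, this sequence has invariant projectors $\Pi_{k,j}$ close to the spectral projectors $\Pi_j$. Put $S_k=\sum_j\Pi_{k,j}\Pi_j$. The Green's function formula for the projectors shows that changing each $M_l$ by at most $\delta_l$ changes $S_k$ by at most $C\sum_le^{-\beta|k-l|}\delta_l$, with $\beta>0$. Hence the block diagonal operator $S_{k+1}^{-1}M_kS_k$ differs from $M$ by $O(e^{-\beta'\min(k,L-k)})$. Moreover, this operator and $S_k$ converge when $L\to\infty$ with $k$ or $L-k$ fixed. Thus $C_L^-=S_0^{-1}$ and $C_L^+=S_L$ satisfy 1) and 2).

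In case 3) the operator $\rho^{-L}D_j$ is a product of factors $R+\epsilon_k$ with errors as above, and all powers of $R$ are bounded. Moving the errors of the first half to the right and those of the second half to the left, we write the product as $J_L^+R^LJ_L^-$, where $J_L^\pm$ converge to invertible operators. We absorb $J_L^\pm$ into $C_L^\pm$. \qed
\end{proof}

The closeness of $V^\pm$ to $f'(p)$ is always achieved by shifting time by whole periods. We do this without further comment.

\section{The model system}\label{S3}
Let the matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on each factor of $(\T^2)^{130}=\T^{258}\times\T^2$, where $\T=\R/\mathbb Z$. We write points as $(\omega,\eta)$ and label $256$ of the coordinates of $\omega$ as $\omega_{jk}$, $1\le j,k\le16$. Take the suspension flow with a constant roof $T_0$ chosen so that its nonzero exponents are $\pm13/2$. Embed its $261$-dimensional phase space into $\R^{m-86}$. Using a metric connection, extend the vector field to a field $g$ whose flow contracts the normal bundle by the factor $e^{-7t}$.

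Choose points $\eta_1,\eta_2\in\T^2$ that are homoclinic to $0$ and lie on different orbits. Let $O_1,O_2$ be small disjoint neighborhoods of them containing no other points of the closures of these orbits. Put $\mathcal B_i=\T^{258}\times O_i\times(0,T_0)$. For $u=(y,\zeta,z)\in\R^{m-86}\times\R^{16}\times\R^{70}$ in a large ball we define
\begin{equation}
f_0(y,\zeta,z)=\bigl(g(y),\,A_1(y)\zeta,\,A_2(y)z\bigr),
\end{equation}
and we extend $f_0$ to an element of $\mathfrak F$. On the suspension the matrices $A_i$ are chosen as follows.

Outside a compact subset of $\mathcal B_1$ we put $A_1=\diag(\nu_1,\dots,\nu_{16})$, where $\nu_1>\dots>\nu_{16}$ and
\[
\nu_1,\dots,\nu_4\in I_1,\qquad\nu_5,\dots,\nu_8\in I_2,\qquad\nu_{j+8}=\nu_j-4,
\]
with $I_1=[-0.14,-0.06]$ and $I_2=[-0.24,-0.16]$; the endpoints are avoided. Along the segment crossing $\mathcal B_1$ over $(\omega,\eta_1)$, the equation $\dot\zeta=A_1\zeta$ has the transition matrix
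\begin{equation}\label{swap0}
J+\tfrac1{100}(\sin2\pi\omega_{jk})_{j,k},\qquad J=\begin{pmatrix}0&\mathrm{Id}_8\\-\mathrm{Id}_8&0\end{pmatrix}.
\end{equation}
This is possible because \eqref{swap0} is homotopic in $GL_{16}(\R)$ to the constant map $\mathrm{Id}$.

Write $z=(z^+,z^-)\in\R^{35}\times\R^{35}$ and put $\kappa=33/2$. Outside a compact subset of $\mathcal B_2$ we put $A_2z=(\kappa z^+,-\kappa z^-)$. The transition across $\mathcal B_2$ over $(0,\eta_2)$ is the rotation $(z^+,z^-)\mapsto(-z^-,z^+)$.

\subsection{\textbf{Homogeneous orbits}}
Solutions of the ODE $\dot u=f(u)$ solve \eqref{RD}. Let $\mathcal E_\mu$ be the eigenspace of the scalar Neumann operator $-\Delta$ with the eigenvalue $\mu$; the eigenvalues are the sums of three squares. If $\Phi(t,s)$ is the linearized flow of the ODE along a solution, then
\begin{equation}\label{sect}
G(t,s)=\bigoplus_\mu e^{-\mu(t-s)}\Phi(t,s)\otimes\mathrm{Id}\quad\text{on}\quad\HH=\bigoplus_\mu\R^m\otimes\mathcal E_\mu.
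\end{equation}

Let $\gamma$ be the periodic orbit over $(0,0)$ with $\zeta=0$, $z=0$, or its continuation for $f$ near $f_0$. If $\chi_1\ge\dots\ge\chi_m$ are its rates for the ODE, then its rates for \eqref{RD} are $\chi_j-\mu$. The list $\chi_j$ consists of positive numbers close to half-integers, a simple zero, sixteen simple rates which we still denote by $\nu_j$, and numbers below $-6$. Hence $\gamma$ is hyperbolic for \eqref{RD}; this defines $n_0$. Its only rates in $[-0.3,0)$ are $\nu_1,\dots,\nu_8$.

Let $\sigma$ be an orbit of the ODE homoclinic to $\gamma$. A pair of bases of $\R^m$, at the times $0$ and $T_0$, is \emph{adapted} if the following holds whenever $\chi_j>\chi_{j+1}$: the first $j$ vectors of the first basis span $\E_j(0)$, and the last $m-j$ vectors of the second span $\F_j(T_0)$. Here $\E_j,\F_j$ refer to the ODE. For $4\times4$ matrices $q_1,q_2$ put
\[
J(q_1,q_2)=\begin{pmatrix}\diag(q_1,q_2)&\mathrm{Id}_8\\-\mathrm{Id}_8&0\end{pmatrix}.
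\]
Let $\Lambda\subset\{\zeta=0,z=0\}$ be the union of the orbits of $f_0$ over $\T^{258}\times\{0,\eta_1\}$. It is a compact hyperbolic set of the ODE.

\begin{lemma}\label{swap}
Let $f$ be sufficiently close to $f_0$, let $\mathfrak O$ be any neighborhood of $f$, and let $r_0\ge1$. There are $\epsilon>0$, orbits $\sigma_1,\dots,\sigma_{r_0}$ of the ODE that lie near $\Lambda$ and are homoclinic to $\gamma$, and small disjoint closed balls $B_r$ near $\T^{258}\times\{\eta_1\}\times\{T_0/2\}$, with $B_r$ disjoint from $\sigma_{r'}$ for $r'\ne r$, such that the following holds.

For any $\|q_1\|,\|q_2\|\le\epsilon$ one can change $f$ inside $B_r$, continuously in $(q_1,q_2)$ and keeping $\sigma_r$, so that in fixed adapted bases
\begin{equation}\label{nf}
\Phi(T_0,0)=\diag\bigl(M^u,\,1,\,J(q_1,q_2),\,M^s\bigr)\quad\text{along }\sigma_r.
\end{equation}
The matrices $M^u,M^s$ are fixed and have nonzero leading principal minors. These changes can be made independently for all $r$ without leaving $\mathfrak O$.
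\end{lemma}
\begin{proof}
By structural stability of hyperbolic sets \cite[Section 18.2]{KH}, there is a continuous injection $\phi\colon\Lambda\to\R^m$, close to the inclusion, which takes orbits of $f_0$ to orbits of $f$ with a small change of speed. Let $\sigma_\omega$ be the trajectory starting at $\phi(\omega,\eta_1,0)$.

For $t\le0$ and for $t\ge T_0$ its variational equation has dichotomies separating the unstable directions, the flow direction, each of the rates $\nu_j$, and the strongly stable directions. By roughness they are uniform in $\omega$. Hence the corresponding flags are continuous in $\omega$ and close to those of $f_0$. Intersecting them, we split $\R^m$ along $\sigma_\omega$ into four invariant bundles: the unstable one, $\R\dot\sigma_\omega$, a bundle $\mathcal N$ close to the $\zeta$-space, and the strongly stable one. This splitting is compatible with both flags.

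The backward flag at time $0$ and the forward flag at time $T_0$ cut out complete flags in $\mathcal N$. We identify $\mathcal N$ with $\R^{16}$ by projection and take the unitriangular bases adapted to these flags. In these bases $\Phi(T_0,0)|_{\mathcal N}$ is a matrix $M(\omega)$ which is continuous in $\omega$ and uniformly close to \eqref{swap0}. Apply the Poincar\'e--Miranda theorem on the cube $|\omega_{jk}|\le1/4$. It shows that $M(\omega)=J$ has a solution for every value of the two remaining coordinates.

Take distinct solutions $\omega^1,\dots,\omega^{r_0}$ and small balls $B_r$ about $\sigma_{\omega^r}(T_0/2)$. Since $\phi$ is injective, for $\omega$ near $\omega^r$ the orbit $\sigma_\omega$ meets $B_r$ in one arc and misses the other balls. In flow box coordinates, add to $f$ a cut-off field that is linear in the transverse variables. It vanishes on the arc, and in this way $\Phi(T_0,0)$ can be turned into any nearby operator with the same value on $\dot\sigma_\omega(0)$. The added field depends continuously on this operator and tends to zero with its change, uniformly in $\omega$. The backward flag at $0$ and the forward flag at $T_0$ are not affected.

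Points homoclinic to $0$ are dense in $\T^{258}$. Take such a point $\omega$ very close to $\omega^r$ and put $\sigma_r=\sigma_\omega$. Then $M(\omega)$ is as close to $J$ as we wish. Complete the bases to adapted ones inside the other three bundles. Since matrices with nonzero leading minors are dense, we reach \eqref{nf} by an arbitrarily small change. \qed
\end{proof}

By \eqref{sect} and \eqref{nf}, each $\sigma_r$ is a transversal connection of \eqref{RD} for all $q_1,q_2$, because only leading minors of $\diag(M^u,1)$ are involved.

\subsection{\textbf{An inhomogeneous homoclinic orbit}}
Let $\varphi_1,\dots,\varphi_{35}$ be the eigenfunctions $\prod_i\cos k_ix_i$ with $k_i\ge0$ and $k_1+k_2+k_3\le4$. Their eigenvalues satisfy $\mu_j\le16<\kappa$. Let $h$ be the solution of \eqref{RD} for $f_0$ with $y(0)=(0,\eta_2,0)$, $\zeta=0$, and
\[
z^-=0,\qquad z_j^+(t,x)=e^{(\kappa-\mu_j)t}\varphi_j(x)\qquad\text{for }t\le0.
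\]
After the passage through $\mathcal B_2$ we have $z^+=0$. So $h$ is homoclinic to $\gamma$.

Put $x_*=(\frac\pi2,\frac\pi2,\frac\pi2)$ and $X_*=(0,x_*)$. The value $u_*=h(X_*)$ has $z\ne0$. It is attained only at $X_*$, since $y$ determines $t$ and the functions $\cos x_i$ determine $x\in\overline\Omega$.

We claim that $h$ is \emph{free} at $X_*$ in the sense of J.~Nash \cite{Nash}: its $14$ derivatives of orders one and two in $(t,x)$ are linearly independent. Indeed, a relation between them gives a polynomial $Q(\tau,\xi)$ of degree at most two with $Q(0)=0$ and $Q(\kappa+\Delta,\nabla)\varphi_j(x_*)=0$ for all $j$. The $\varphi_j$ span the polynomials of degree at most four in the local coordinates $\cos x_i$, so they realize all $4$-jets at $x_*$. Hence $Q(\kappa+|\xi|^2,\xi)\equiv0$. Then $Q$ is a constant multiple of $\tau-\kappa-|\xi|^2$, and $Q(0)=0$ gives $Q=0$.

\section{Localized perturbations}\label{S4}
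Fix open balls $\mathcal D'\Subset\mathcal D\Subset\R\times\Omega$ about $X_*$ such that $h$ is a free embedding of $\overline{\mathcal D}$. Fix an open ball $B_*$ about $u_*$ whose closure misses $\{z=0\}$ and has its $h$-preimage in $\mathcal D'$. Let $\delta>0$ be sufficiently small.

A complete trajectory $u$ is \emph{admissible} if there are times $t_k$ (possibly none) such that the time translates $t_k+\overline{\mathcal D}$ are disjoint and
\[
u^{-1}(\overline B_*)\subset\bigcup_k(t_k+\mathcal D'),\qquad\|u(t_k+\cdot)-h\|_{C^2(\overline{\mathcal D})}<\delta.
\]
For a connection we require the same of its limit orbits. The sets $u(t_k+\mathcal D)\cap B_*$ are the \emph{sheets} of $u$. They are nonempty, relatively closed, freely embedded four-dimensional submanifolds of $B_*$. The orbits $\gamma$, $\sigma_r$ and $h$ are admissible. Admissibility is preserved under continuation by small perturbations and under gluing with large $L$.

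\begin{lemma}\label{rigid}
Let $u,v$ be admissible trajectories of the same system.

1) If a solution $w$ of the variational equation of $u$ is tangent to a sheet on an open part of it, then $w\in\R\dot u$.

2) If a sheet of $v$ and a sheet of $u$ have a common open part, then $v$ is a time shift of $u$, and the shift identifies the two sheets.
\end{lemma}
\begin{proof}
1) Write $w=au_t+b\cdot\nabla u$ on a small ball. Since $u_t$ and $\partial_iu$ solve the variational equation, we get
\[
(a_t-\Delta a)u_t+(b_t-\Delta b)\cdot\nabla u-2\nabla a\cdot\nabla u_t-2\sum_{i,j}\partial_jb_i\,\partial_i\partial_ju=0.
\]
By freeness, $a$ is constant and $b$ is a time-independent Killing field of $\R^3$. By \textbf{(UC)} the formula for $w$ holds for all $x\in\R^3$. So $b\cdot\nabla u$ is invariant under the reflections in the six faces. Since $u$ is an immersion on an open set, the affine field $b$ is itself invariant under them. Then $b_i$ vanishes on both planes $x_i=0$ and $x_i=\pi$, and hence $b=0$. By forward and backward uniqueness, $w=a\dot u$ at all times.

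2) After time shifts we have $v=u\circ(\tau,\xi)$ on a ball in $\mathcal D'$, where $(\tau,\xi)$ is $O(\delta)$-close to the identity in $C^1$. The equation gives $v_t-\Delta v=(u_t-\Delta u)\circ(\tau,\xi)$. Comparing the coefficients of the second derivatives of $u$, we get $\nabla\tau=0$ and $\nabla\xi_i\cdot\nabla\xi_j=\delta_{ij}$. So $\xi(t,\cdot)$ is a rigid motion. The coefficients of the first derivatives then give $\tau_t=1$ and $\xi_t=0$. By \textbf{(UC)}, $v(t,x)=u(t+c,\xi x)$ for all $x\in\R^3$.

Let $\varsigma$ be the reflection in a face. Then $u(t+c,\cdot)$ is invariant under the rigid motion $\varsigma\xi\varsigma\xi^{-1}$, which is $O(\delta)$-close to the identity on $\Omega$. Since $u$ is injective on $\mathcal D$, this motion is the identity. Thus $\xi$ preserves the plane of each face, and so $\xi=\mathrm{id}$. \qed
\end{proof}

Consider a finite list of distinct admissible connections and periodic orbits that contains the limit orbits of its members. Let $u$ be a member that has a sheet and is not a limit orbit of another member. By Lemma \ref{rigid}, each of the countably many other sheets in the list meets this sheet in a closed nowhere dense set. The union of the other sheets is closed in $B_*$, since they accumulate only on sheets of limit orbits. By Baire's theorem there is a ball in $B_*$ which meets the chosen sheet and no other one. We call it a \emph{private ball} of $u$. A small closed space-time ball $\mathcal P$ which $u$ maps into it is a \emph{private patch}.

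A perturbation of $f$ supported in a private ball of $u$ does not affect the other members of the list or their variational equations. Using a tubular neighborhood of the sheet, we get perturbations of two kinds. Those of the \emph{first kind} take prescribed values $g\in C_0^\infty(\mathcal P;\R^m)$ along $u$. Those of the \emph{second kind} vanish along $u$ and replace $f'(u)$ by $f'(u)+W$. Here $W$ is any element of the Fr\'echet space $\mathcal W$ of smooth matrices supported in $\mathcal P$ with $Wu_t=W\partial_iu=0$. In both cases the perturbation depends linearly and continuously on the data.

Let $\mathcal P\subset(t_0,t_1)\times\Omega$; for a periodic orbit let $t_1-t_0$ be its least period. Denote by $G_W$ the evolution operator of $f'(u)+W$ from $t_0$ to $t_1$.

\begin{lemma}\label{control}
1) The integrals $\int_{t_0}^{t_1}G(t_1,s)g(s)\,ds$ with $g\in C_0^\infty(\mathcal P;\R^m)$ are dense in $\HH$. If $w\notin\R\dot u(t_0)$, then the vectors $\frac d{ds}G_{sW}w|_{s=0}$ with $W\in\mathcal W$ are dense in $\HH$.

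2) Let $E,F$ be closed subspaces with $\dim E=\operatorname{codim}F<\infty$ and $\dot u(t_1)\notin F$. Then $G_WE\oplus F=\HH$ for an open dense set of $W\in\mathcal W$.

3) Let $\Theta$ be a smooth real function near $G_0\in\mathcal L(\HH)$ with $d\Theta(Y)=\sum_{j=1}^k(Yw_j,\psi_j)$ at $G_0$. Suppose that $d\Theta(Y)\ne0$ for some $Y$ with $Y\dot u(t_0)=0$. Then $\Theta(G_W)$ is not constant near $W=0$.
\end{lemma}
\begin{proof}
1) A vector orthogonal to all the integrals generates an adjoint solution vanishing on $\mathcal P$, so it is zero by \textbf{(UC)}. The same is true for any smaller patch. By Lemma \ref{rigid}, the solution starting at $w$ has a nonzero normal component on some smaller patch. There every $g$ is obtained by applying some $W\in\mathcal W$ to this solution, and Duhamel's formula gives the second claim.

2) In a given open subset of $\mathcal W$ take a point where the rank of $G_W\colon E\to\HH/F$ is maximal, and regard it as the new origin. If this map has a kernel vector $w\neq0$, then $w\notin\R\dot u(t_0)$. By 1), some first variation sends $w$ outside the range. This increases the rank, a contradiction.

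3) We may assume that the $\psi_j$ are linearly independent. Extend $w_j$ and $\psi_j$ to solutions of the variational and the adjoint equations. Suppose that $\Theta(G_W)$ is constant. Let $\mathbf n$ be a unit normal field of the sheet over $\mathcal P$, and let $e\in\R^m$. Differentiate $\Theta(G_W)$ in the two directions $\beta_1\mathbf n\mathbf n^{\top}$ and $\beta_2e\mathbf n^{\top}$. Let the functions $\beta_1,\beta_2$ tend to point masses at interior points $X'=(t',x')$ and $X=(t,x)$ of $\mathcal P$, with $t>t'$. If $\Gamma$ is the fundamental solution of the variational equation, we obtain
\begin{equation}\label{second}
\varkappa(X)\;\mathbf n(X)\cdot\Gamma(X,X')\mathbf n(X')=-d^2\Theta(Y',Y_X),
\end{equation}
where $\varkappa(X)=\sum_j(\mathbf n\cdot w_j)(X')\,e\cdot\psi_j(X)$, and $Y',Y_X$ are the limits of the first variations of $G_W$. These are rank-one operators. Since $\mathcal P$ is separated from the times $t_0$ and $t_1$, the operator $Y_X$ is a smooth function of $X\in\mathcal P$. So the right-hand side of \eqref{second} is smooth in $X$ across $X'$.

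Suppose that $\varkappa$ is not flat at $X'$. Let $Q$ be the leading part of its Taylor series under parabolic scaling, and let $l$ be its degree. Put $X=X'+(\epsilon^2s,\epsilon x)$ with $s>0$, multiply \eqref{second} by $\epsilon^{3-l}$, and let $\epsilon\to0$. The left-hand side tends to $Q(s,x)(4\pi s)^{-3/2}e^{-|x|^2/4s}$. A finite limit of the right-hand side must be a polynomial. This is a contradiction.

Hence for every $X'$ the vector $((\mathbf n\cdot w_j)(X'))_j\in\R^k$ is orthogonal to the span $Z(X')$ of all the vectors $(e\cdot\partial^\beta\psi_j(X'))_j$. Near a point where $\dim Z$ is maximal, $Z$ is a smooth bundle closed under differentiation, so it is constant. A vector orthogonal to it gives a combination of the $\psi_j$ that vanishes on an open set. By \textbf{(UC)} we get $Z=\R^k$ there. So all $w_j$ are tangent to the sheet on an open set, and $w_j\in\R\dot u$ by Lemma \ref{rigid}. This contradicts the assumption on $d\Theta$. \qed
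\end{proof}

By item 2), an arbitrarily small perturbation of $f_0$ of the second kind makes $h$ transversal. \emph{We define $\mathfrak U$ as a small neighborhood of the resulting nonlinearity.} For all $f\in\mathfrak U$, Lemma \ref{swap} applies and the continuation of $h$ is an admissible transversal homoclinic orbit of $\gamma$.

\section{Tangencies at every gap}\label{S5}
Fix $K\ge1$ and a nonempty open set $\mathfrak O\subset\mathfrak U$. In this and the next section we make finitely many successive perturbations of some $f\in\mathfrak O$, each so small that we stay in $\mathfrak O$. Private balls are always chosen with respect to all the orbits selected so far.

The multipliers of $\gamma$ have large multiplicities, so we first find a periodic orbit with a better spectrum.

\begin{lemma}\label{hub}
There are $f\in\mathfrak O$, an admissible periodic orbit $p$ with a gap index $N\ge n_0+K$, and admissible transversal connections $c_-$ from $p$ to $\gamma$ and $c_+$ from $\gamma$ to $p$, all lying near $h\cup\gamma$, with the following properties.
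\begin{description}
\item[\textbf{(NR)}] The multipliers of $\gamma$ for the ODE are simple, and the rates of distinct nonconjugate multipliers are incongruent modulo $1$.
\item[\textbf{(ROT)}] On the spectral subspace between any two consecutive gap indices in $[n_0,N]$, the monodromy of $p$ is a multiple of the identity on a line or of an irrational rotation of a plane.
\end{description}
\end{lemma}
\begin{proof}
Condition \textbf{(NR)} is open, and it is achieved by perturbing $f'$ along an arc of $\gamma$, as in Lemma \ref{swap}. Choose a gap index $N\ge n_0+K$ of $\gamma$ and make $h$ $N$-transversal by Lemma \ref{control}. Lemma \ref{glue} gives $p$ and $c_\pm$. By Lemma \ref{pass}, the monodromy of $p$ is conjugate to $B_L\diag(D_1,D_2)$, where $D_1$ has size $N$ and $\|D_1^{-1}\|\|D_2\|\to0$. The operators $B_L$ converge, and the upper left block of the limit is invertible by $N$-transversality. The usual invariant cone argument shows that $N$ is a gap index of $p$ for large $L$.

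Now perturb $f$ by $W\in\mathcal W$ in a private patch of $p$, taken for the list consisting of $p$ alone. Let $\mathsf M(G)$ be the matrix of an operator $G$ near $G_0$ on its spectral subspace for the multipliers with numbers $n_0+1,\dots,N$, in the basis obtained from a fixed projection. The differential $d\mathsf M(Y)$ depends only on the restriction of $Y$ to this subspace. It is already surjective on the operators with $Y\dot p=0$.

The matrices violating \textbf{(ROT)} form countably many semialgebraic sets with empty interior. So they are covered by countably many compact pieces of smooth hypersurfaces. If \textbf{(ROT)} failed for all small $W$, then by Baire's theorem an open set of $W$ would be mapped into one hypersurface. This contradicts item 3) of Lemma \ref{control}, applied at a point of that open set. Finally, $c_\pm$ persist by transversality. \qed
\end{proof}

A \emph{loop} will mean an admissible transversal homoclinic orbit of $p$. A loop is \emph{$n$-tangent} if $\E_n\cap\F_n\ne\{0\}$ for its variational equation. The next theorem is the only place where we use the absence of large spectral gaps.

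\begin{theorem}\label{tang}
After a further small perturbation that leaves $f$ unchanged near $p$, there are $K$ $n$-tangent loops for every gap index $n\in(n_0,N]$ of $p$. All these loops are distinct.
\end{theorem}
\begin{proof}
Apply Lemma \ref{swap} with one orbit $\sigma_r$ for each required loop. The balls $B_r$ miss $\gamma$, $p$ and $c_\pm$. Fix $\sigma=\sigma_r$ and the index $n$ assigned to it. We look for the loop in the form $c_-*\sigma*c_+$, with $q=(q_1,q_2)$ as a parameter.

Let $\lambda<0$ be the $n$-th rate of $\gamma$ for \eqref{RD}. Let $\HH_1,\HH_2,\HH_3$ be the spectral subspaces of $\gamma$ with the rates greater than, equal to, and less than $\lambda$. Put $l=n-\dim\HH_1$, so that $1\le l\le\dim\HH_2$. By \textbf{(NR)} and \eqref{sect}, item 3) of Lemma \ref{pass} applies to $\HH_2$. We let $L\to\infty$ along a sequence with $R^L\to\mathrm{Id}$.

\emph{Step 1: the limit problem.} Let $C^+$ be the operator of Lemma \ref{pass} for the beginning of $c_+$. By Lemma \ref{control} we may assume that $(C^+)^{-1}\F_n$, taken along $c_+$, is complementary to the sum of $\HH_1$ and an $l$-dimensional subspace of $\HH_2$. Then it is given by equations
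\[
\xi_1+S_{12}\xi_2+S_{13}\xi_3=0,\qquad S_{22}\xi_2+S_{23}\xi_3=0,
\]
where $S_{22}\colon\HH_2\to\R^l$ is onto. Its preimage under $\diag(D_1,D_2,D_3)$ therefore converges to $U'\oplus\HH_3$, where $U'=\ker S_{22}$.

Let $C^-$ be the operator of Lemma \ref{pass} for the end of $c_-$. Let $U''\subset\HH_2$ be a subspace of codimension $l$, to be specified below. By Lemma \ref{control} we may assume that $C^-\E_n$, taken along $c_-$, is complementary to $U''\oplus\HH_3$. Its image under $\diag(D_1,D_2,D_3)$ then converges to $\HH_1\oplus U$. Here $U$ is the projection of $C^-\E_n\cap(\HH_2\oplus\HH_3)$ to $\HH_2$, and $U\oplus U''=\HH_2$.

Both limits are locally uniform in the initial subspace. Hence, uniformly in $q$, the space $\E_n$ of the glued loop at the beginning of $\sigma$ and its space $\F_n$ at the end of $\sigma$ converge to spaces $E$ and $F$ that do not depend on $q$. Use \eqref{sect} and the adapted bases, transported along $\sigma$, and assign the rate $\chi_j-\mu$ to the $j$-th coordinate in $\R^m\otimes\mathcal E_\mu$. Then $E$ is the sum of the coordinates with rates greater than $\lambda$ and a copy of $U$ in the coordinates with the rate $\lambda$. Likewise $F$ is the sum of the coordinates with rates less than $\lambda$ and a copy of $U'$.

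The loop is $n$-tangent exactly when the evolution operator induces a singular map $O_L(q)\colon\E_n\to\HH/\F_n$. After the natural identifications, $O_L(q)$ is continuous in $q$ and converges uniformly to the map $O(q)\colon E\to\HH/F$ induced by \eqref{sect} and \eqref{nf}.

\emph{Step 2: the case $\lambda\in I_1$.} Here $\lambda=\nu_j$ with $j\le4$, the space $\HH_2$ is a line in the summand $\mu=0$, and $U'=U''=\{0\}$. Take $q_2=\epsilon\,\mathrm{Id}$ and $q_1=\epsilon\diag(s,1,1,1)$ with $s\in[-1,1]$. Then $\det O$ is a nonzero multiple of $s$. So for large $L$ the determinant of $O_L$ vanishes for some $s$.

\emph{Step 3: the remaining case.} Now $\lambda<\min I_1$. There is $i\in\{1,2\}$ with
\[
\lambda<\min I_i\quad\text{and}\quad\lambda\notin I_i+\mathbb Z.
\]
Indeed, if $i=1$ fails, then $\lambda<-1$ and $i=2$ works. Put $q_{3-i}=\epsilon\,\mathrm{Id}$. Let $q_i$ be the matrix of left multiplication by a quaternion of modulus at most $\epsilon$.

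Call \emph{active} the eight coordinates of $\R^m$ with the rates $\nu_j$ and $\nu_{j+8}$, where $\nu_j\in I_i$. Call the other coordinates \emph{passive}. The matrix \eqref{nf} is the direct sum of the active block $\left(\begin{smallmatrix}q_i&\mathrm{Id}\\-\mathrm{Id}&0\end{smallmatrix}\right)$ and a constant passive block with nonzero leading principal minors. The space $\HH_2$ is passive. So $O(q)$ is the direct sum of an active part and a constant passive part.

The compressions of the passive evolution operator to the rates greater than $\lambda$, and to the rates at least $\lambda$, are invertible. Their Schur complement is therefore an automorphism $S$ of $\HH_2$, and the passive part of $O$ is invertible if and only if $SU\cap U'=\{0\}$. We ensure this by taking $U''=S^{-1}U'$ in Step 1.

Let $\mu_*\ge0$ be the largest integer with $\lambda+\mu_*<\min I_i$. Up to positive factors, the active part of $O(q)$ in the summand $\mu$ is
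\[
\begin{pmatrix}q_i&\mathrm{Id}\\-\mathrm{Id}&0\end{pmatrix}\otimes\mathrm{Id}_{\mathcal E_\mu}\ \text{ if }\mu\le\mu_*-4,\qquad q_i\otimes\mathrm{Id}_{\mathcal E_\mu}\ \text{ if }\mu_*-3\le\mu\le\mu_*,
\]
and it is absent if $\mu>\mu_*$. The blocks of the first type are invertible on the whole quaternionic ball. The four integers $\mu_*-3,\dots,\mu_*$ include zero or a positive integer congruent to $1$ modulo $4$, and hence a sum of three squares. So $O(q)$ contains $k\ge1$ blocks $q_i$.

Left multiplication $S^3\to SO(4)$ generates the stable group $\pi_3(O)=\mathbb Z$ \cite[\S\S22--24]{Steenrod}, and direct sums add stable classes. Thus, on the boundary sphere of the ball, $O$ is invertible and represents $k\ne0$. The same holds for $O_L$ with large $L$. Consequently $O_L$ cannot be invertible on the whole ball.

\emph{Step 4: all loops at once.} The general position conditions of Step 1 are open, and there are finitely many of them. We arrange them for all $r$, first along $c_+$ and then along $c_-$, before any gluing. For large $L$ the $r$-th loop misses the balls $B_{r'}$ with $r'\ne r$. So the parameters can be chosen independently, and the loops are distinct. \qed
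\end{proof}

\section{Strongly asymptotic loops and the proof of the main theorem}\label{S6}
From now on $T$, the multipliers and the gap indices refer to $p$. Let $n\ge n_0$ be a gap index. Two distinct loops $u,v$, with chosen parametrizations, form an \emph{$n$-pair} if $v-u\in\F_n$ for their difference equation. This is a condition on the decay rate of $v-u$ only. Any two distinct loops with the same asymptotic phase at $+\infty$ form an $n_0$-pair. We normalize pairs so that $u-p\to0$ as $t\to+\infty$.

\begin{lemma}\label{entry}
Let $(u,v)$ be an $n$-pair. There is a family of perturbations $f_a$, $a\in\R^{n-n_0}$, of the first kind in a private ball of $v$, with the following property. Let $v_a$ be the continuation of $v$ that is asymptotic to $u$. If the time origin is late enough, then the class of $v_a(0)-u(0)$ in the space $\F_{n_0}/\F_n$ of the difference equation of $u,v_a$ has a nondegenerate zero at $a=0$.
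\end{lemma}
\begin{proof}
Let $\mathcal S_{n_0}\supset\mathcal S_n$ be the local strong stable manifolds through $u(0)$ for the two gaps. They are smooth, uniformly in the choice of a late origin. The class of $v^0-u(0)$ in $\F_{n_0}/\F_n$, taken for the difference equation of $u$ and the trajectory of $v^0$, is a smooth function of $v^0\in\mathcal S_{n_0}$. It vanishes exactly on $\mathcal S_n$, and it is a submersion at $u(0)$, again uniformly. So it is a submersion at $v(0)$ if the origin is late. It remains to make $a\mapsto v_a(0)$ transversal to $\mathcal S_n$ in $\mathcal S_{n_0}$.

The tangent spaces of these manifolds at $v(0)$ are the spaces $\F_{n_0}$ and $\F_n$ of the variational equation of $v$. The variation of $v$ caused by a source $g$ lies in $\E_{n_0}$ before the patch and in $\F_{n_0}$ after it. So its value at $t=0$ is the projection of $\int G(0,s)g(s)\,ds$ to $\F_{n_0}$ along $\E_{n_0}$. By Lemma \ref{control} these projections span $\F_{n_0}/\F_n$, and we choose $n-n_0$ sources giving a basis. \qed
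\end{proof}

In any continuous trivialization of the quotient, this zero is isolated and has degree $\pm1$. This is all that we use below.

\begin{lemma}\label{advance}
Let $n<n'$ be consecutive gap indices in $[n_0,N]$. Let $(u,v)$ be an $n$-pair and let $c$ be a third loop, which is $n'$-tangent. Then an arbitrarily small perturbation in private balls of $v$ and $c$ creates an $n'$-pair.
\end{lemma}
\begin{proof}
We may assume that $(u,v)$ is not an $n'$-pair. Let $\HH_0\oplus\HH_1\oplus\HH_2\oplus\HH_3$ be the spectral decomposition at the indices $n_0,n,n'$. (If $n=n_0$, then $\HH_1$ and the parameter $a$ below are absent.) By \textbf{(ROT)}, $M=\rho R$ on $\HH_2$. Parametrize $c$ so that $c-p\to0$ as $t\to-\infty$ and its private patch lies between the times $0$ and $t_1>0$.

Take a nonzero $w\in\E_{n'}(0)\cap\F_{n'}(0)$ along $c$. It is not a multiple of $\dot c(0)$. By Lemma \ref{control}, the map $W\mapsto G_Ww$ modulo $\F_{n'}(t_1)$ is a submersion at $W=0$. So a small perturbation of the second kind puts any vector of $\E_{n'}(0)$ close to $w$ into $\F_{n'}(0)$. We may therefore assume that $w\notin\E_n(0)$.

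By the same lemma there is a linear family $W_b$, $b\in\R^{n'-n}$, such that the vectors $\partial_{b_i}G_{W_b}w|_{b=0}$ lie in $\F_{n_0}(t_1)$ and form a basis of $\F_n/\F_{n'}$. We enlarge it to a family with $b\in\R^{n'-n_0}$, so that these vectors still lie in $\F_{n_0}(t_1)$ and form a basis of $\F_{n_0}/\F_{n'}$. Combine it with the family of Lemma \ref{entry}.

For small $(a,b)$ put $d_L=v_a*c-u*c$, and let $\F^L_k$ be the spaces $\F_k(LT)$ of the corresponding difference equation. They converge to the spaces $\F_k(0)$ of the potential $f'(c)+W_b$. Apply Lemma \ref{pass} to this difference equation and write $C_L^-d_L(0)=(\xi_0^L,\xi_1^L,\xi_2^L,\xi_3^L)$. The two loops have the same asymptotic phase, so
\begin{equation}\label{exit}
\rho^{-L}d_L(LT)=C_L^+\bigl(*,\ \rho^{-L}D_1\xi_1^L,\ R^L\xi_2^L,\ \rho^{-L}D_3\xi_3^L\bigr)\in\F^L_{n_0}.
\end{equation}
The vectors $\xi_j^L$ converge uniformly to functions $\xi_j(a)$. By Lemma \ref{entry}, $\xi_1$ has an isolated zero of degree $\pm1$ at $a=0$. Also $\xi_2(0)\ne0$, since $(u,v)$ is not an $n'$-pair.

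Write $w=C^+(w_0,w_1,w_2,0)$; here $w_2\ne0$. By \textbf{(ROT)} we can multiply $w$ by a nonzero number and choose a sequence $L\to\infty$ so that $R^L\to R_\infty$ and $R_\infty\xi_2(0)=w_2$. Since $c$ is transversal, $C_L^+\HH_0$ is uniformly complementary to $\F_{n_0}^L$. So there is a unique vector
\[
\widetilde d_L=C_L^+\bigl(*,\ w_1,\ R^L\xi_2^L,\ \rho^{-L}D_3\xi_3^L\bigr)\in\F^L_{n_0}.
\]
Consider the following equations for $(a,b)$:
\begin{equation}\label{system}
\xi_1^L-\rho^LD_1^{-1}w_1=0,\qquad[\widetilde d_L]=0\ \text{ in }\F^L_{n_0}/\F^L_{n'}.
\end{equation}
The numbers of equations and unknowns agree. The first equation says that $\widetilde d_L$ is the vector \eqref{exit}. The second then says that $(u*c,v_a*c)$ is an $n'$-pair.

The left-hand sides of \eqref{system} converge uniformly to $\xi_1(a)$ and $[\widetilde d(a,b)]$. Here $\widetilde d(0,b)$ is the vector in $w+\E_{n_0}(0)$ which $G_{W_b}$ maps into $\F_{n_0}(t_1)$. By the choice of $W_b$ it equals $w+O(|b|^2)$, and $b\mapsto[G_{W_b}\widetilde d(0,b)]\in\F_{n_0}/\F_{n'}$ has a nondegenerate zero at $b=0$. So the limit system is triangular and has an isolated zero of degree $\pm1$ at the origin. Hence for large $L$ in our sequence, system \eqref{system} has a solution in any given neighborhood of the origin. \qed
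\end{proof}

\begin{lemma}\label{merge}
Let $u_0,\dots,u_k,c,\widetilde c$ be distinct loops such that $(u_0,u_i)$, $1\le i\le k$, and $(c,\widetilde c)$ are $N$-pairs. Then an arbitrarily small perturbation in their private balls creates distinct loops $v_0,\dots,v_{k+1}$ such that all $(v_0,v_i)$, $i\ge1$, are $N$-pairs.
\end{lemma}
\begin{proof}
Make $c$ $N$-transversal by a perturbation of the second kind. This changes none of the trajectories. Apply Lemma \ref{entry} to each of the $k+1$ pairs, with independent parameters $a_1,\dots,a_{k+1}$. Using the continued loops, put $v_i=u_i*c$ for $0\le i\le k$. Let $v_{k+1}$ be $u_0*\widetilde c$, shifted in time so as to be asymptotic to $v_0$.

Let $\HH_0\oplus\HH_1\oplus\HH_2$ be the spectral decomposition at $n_0$ and $N$. For $1\le i\le k$ apply Lemma \ref{pass} to $d_L=v_i-v_0$, with the notation of the previous proof. By $N$-transversality,
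\[
\F_N^L=\{C_L^+(S_0\eta,S_1\eta,\eta):\eta\in\HH_2\},
\]
where $S_0,S_1$ are uniformly bounded. We impose the equation
\[
\xi_1^L-D_1^{-1}S_1D_2\xi_2^L=0.
\]
If it holds, then $d_L(LT)$ differs from a vector of $\F_N^L$ by an element of $C_L^+\HH_0\cap\F_{n_0}^L=\{0\}$. So $(v_0,v_i)$ is an $N$-pair. As $L\to\infty$, this equation tends to $\xi_1(a_i)=0$.

On the final half-line the pair $(v_0,v_{k+1})$, shifted by $LT$, converges uniformly to the continued pair $(c,\widetilde c)$. So the class of its difference in $\F_{n_0}/\F_N$ tends to the function of $a_{k+1}$ given by Lemma \ref{entry}. We require this class to vanish. The limit of our $k+1$ equations is a product of maps with isolated zeros of degree $\pm1$. Hence for large $L$ they have an arbitrarily small common solution. \qed
\end{proof}

\noindent\textsc{Proof of Theorem \ref{main}.} Fix $\varepsilon>0$ and points $e_0=0,e_1,\dots,e_K\in\R^K$. We show that every nonempty open set $\mathfrak O\subset\mathfrak U$ has a nonempty open subset on which \eqref{uni} holds for some points of $\mathcal A_f$.

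Apply Lemma \ref{hub} and Theorem \ref{tang}. Among the infinitely many loops $c_-*c_+$ choose $2K$ new ones and group them into $K$ $n_0$-pairs. Apply Lemma \ref{advance} repeatedly, using each tangent loop at most once, until all of them become $N$-pairs. At each step the other pairs and the unused tangent loops are unaffected, and for large $L$ the new loops differ from all the earlier ones. Next apply Lemma \ref{merge} $K-1$ times. We get distinct loops $u_0,\dots,u_K$ such that each $(u_0,u_i)$, $i\ge1$, is an $N$-pair.

Let $\HH_0\oplus\HH_1\oplus\HH_2$ be the spectral decomposition at $n_0$ and $N$, and let $|\rho_N|>\rho>|\rho_{N+1}|$. Since $\dim\HH_1\ge K$, we may place the $e_i$ isometrically in $\HH_1$. Perturb each $u_i$, $i\ge1$, by its family from Lemma \ref{entry}. Apply Lemma \ref{pass} to the difference equation of $u_0,u_i$, with $V_L=V^-$ and $V^+=f'(p)$; in this case $C^+=\mathrm{Id}$. Since $\rho^LD_1^{-1}\to0$, the degree argument shows that
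\[
\xi_1^L(a_i)=\rho^LD_1^{-1}e_i
\]
has an arbitrarily small solution $a_i$ for large $L$. For this solution
\[
\rho^{-L}\bigl(u_i(LT)-u_0(LT)\bigr)=C_L^+\bigl(*,\,e_i,\,o(1)\bigr)\in\F_{n_0}(LT).
\]
As $\F_{n_0}(LT)\to\HH_1\oplus\HH_2$, this vector is $e_i+o(1)$. So the points $u_i(LT)$ satisfy \eqref{uni} with $r=\rho^L$.

These points lie on transversal homoclinic orbits. Therefore they belong to the attractor and persist under small changes of $f$, and the strict inequalities \eqref{uni} persist as well. Thus \eqref{uni} can be realized on an open dense subset of $\mathfrak U$. We let $\mathfrak R$ be the intersection of these subsets over all $K$, all configurations with rational coordinates, and all rational $\varepsilon>0$. \qed

\begin{remark}
The theorem also holds for the norm of any fixed space $\mathcal D((1-\Delta)^\alpha)$, $\alpha>0$. In the last step one chooses $e_i\in\HH_1$ so that the vectors $Me_i$ form the required configuration in that norm, and looks at the trajectories one period later.
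\end{remark}

\section{Inertial manifolds and frequency-domain methods}\label{S7}
\subsection{\textbf{Absence of Lipschitz reductions}}
Let us prove Corollary \ref{cor}. Applying \textbf{(UNI)} to regular simplices, we find arbitrarily large finite subsets of $\mathcal A_f$ whose mutual distances all lie in one interval $[r,2r]$. In a space of finite Assouad dimension such subsets have bounded cardinality. Finite Assouad dimension is inherited by subsets, bi-Lipschitz images and finite unions \cite{Robinson}. Subsets of $\R^n$ have it, and therefore so do compact subsets of finite-dimensional Lipschitz manifolds. This proves the claims for $\Omega$.

A solution of \eqref{RD} can be extended evenly to the torus and regarded as independent of $x_4,\dots,x_d$. So the attractors of the other problems contain similar copies of $\mathcal A_f$, and the corollary is proved.

For $d\le2$ the sums of $d$ squares have arbitrarily large gaps, and the Spectral Gap Condition holds for every $f\in\mathfrak F$ \cite{FST,MPS}. So for the cube $(0,\pi)^d$ and $m\ge608$ the following are equivalent:
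\begin{enumerate}
\item[1)] the spectral gaps of the Laplacian are unbounded;
\item[2)] every $f\in\mathfrak F$ has an inertial manifold;
\item[3)] for a residual set of $f\in\mathfrak F$ the attractor has a bi-Lipschitz embedding into some $\R^n$.
\end{enumerate}

\subsection{\textbf{Quadratic Lyapunov functionals}}
The Frequency Theorem is used in \cite{Ani} to construct a bounded quadratic form $\mathcal V$ that is nonnegative on a subspace $\HH^+$ of finite codimension and satisfies
\begin{equation}\label{H3}
e^{2\nu t}\mathcal V(w(t))-e^{2\nu s}\mathcal V(w(s))\le-\delta\int_s^te^{2\nu\tau}|w(\tau)|^2d\tau
\end{equation}
for all differences $w$ of solutions and all $s\le t$, with some $\nu,\delta>0$. For $f\in\mathfrak R$ no such form exists, even if it is chosen for this particular $f$ and \eqref{H3} is required only on the attractor.

Indeed, on the attractor we can put $t=0$ and let $s\to-\infty$. Since $|w(0)|\le C|w(\tau)|$ for $\tau\in[-1,0]$, this gives $\mathcal V(w(0))\le-c|w(0)|^2$. On the other hand, $\mathcal V(w)\ge-C|w||\Pi w|$, where $\Pi$ is the orthogonal projector onto $(\HH^+)^\perp$. So the finite-rank map $\Pi$ would be bi-Lipschitz on $\mathcal A_f$, contrary to Corollary \ref{cor}.

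\subsection{\textbf{Limits of the method}}
Our proof depends on the exact decomposition \eqref{sect} along a large set of homogeneous solutions. For this reason it does not cover pairwise distinct diffusion coefficients, and it does not decide the existence of inertial manifolds for the two-dimensional Navier--Stokes equations. It also gives genericity only in the sense of Baire, which leaves the following question.

\begin{problem}
Does \textbf{(UNI)} hold for all $f$ in some nonempty open subset of $\mathfrak F$, or at least for almost all parameters in typical finite-dimensional families in $\mathfrak U$?
\end{problem}

\end{document}
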